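\documentclass[12pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\addtokomafont{section}{\rmfamily}
\addtokomafont{subsection}{\rmfamily}
\usepackage{indentfirst}

\swapnumbers
\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[satz]{Definition}
\newtheorem{bem}[satz]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\LL}{\Delta_{\mathrm{L}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
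\newcommand{\V}{\mathcal{V}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{\rmfamily On the flexibility of products of projective lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that no fixed number of Koiso's obstructions rules out the Einstein deformations of all symmetric spaces of compact type. For every $k$, the symmetric metric on $(\CP^1)^N$ has nonzero infinitesimal Einstein deformations that are integrable to order $k$, once $N$ is large enough. We also construct non-Kähler Einstein metrics on $(\CP^1)^N$ whose distance from the symmetric metric is exponentially small in $N$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A closed Einstein manifold $(M,g)$ with $\Ric_g=Eg$ is \emph{rigid} if it defines an isolated point of the Einstein moduli space. Its \emph{infinitesimal Einstein deformations} are the trace-free and divergence-free solutions of $\LL h=2Eh$. They form a finite-dimensional space $\varepsilon(g)$. An element $h\in\varepsilon(g)$ is \emph{integrable to order $k$} if some curve $g_t=g+th+O(t^2)$ satisfies $\Ric_{g_t}=Eg_t+O(t^{k+1})$. For $E\neq0$, this agrees after rescaling with the usual definition at fixed volume. Since the work of Koiso \cite{Koiso82,Koiso83}, the standard way to prove rigidity has been to find an order to which no nonzero $h$ is integrable. See \cite[\S12]{besse} and \cite{survey} for background.

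The main test case is that of symmetric spaces of compact type. Koiso determined their infinitesimal deformations and showed that those of $\CP^{2n}\times\CP^1$ are obstructed to second order \cite{Koiso80,Koiso82}. The same was later proved for $\mathrm{SU}(2n+1)$ \cite{BHMW}, for the Grassmannians of $\mathbb{C}^{2n+1}$ \cite{NS23,SS,Hall24}, and for $\mathrm{SU}(2n+1)/\mathrm{SO}(2n+1)$ \cite{HSS}. On the other deformable irreducible spaces, and on $\CP^{2n+1}\times\CP^1$, some deformations survive the second order. Both \cite{SS} and \cite{HallP} point to the third order as the next step. The third order does settle the corresponding problem for Ricci solitons on $S^2\times S^2$ \cite{SZ} and on $\CP^n$ \cite{LZ}. For Kähler--Einstein metrics it is studied in \cite{Nagy}.

One may therefore hope that the third order, or at least some fixed order, obstructs all deformations of all symmetric spaces of compact type. We show that this fails already for products of two-spheres. From now on
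\[M=(\CP^1)^N=(S^2)^N,\qquad g=g_1+\ldots+g_N,\qquad\Ric_g=g.\]

\begin{satz}
\label{main}
For every $k$ there is a number $N(k)$ such that for $N\geq N(k)$, the symmetric metric on $(\CP^1)^N$ has a nonzero infinitesimal Einstein deformation which is integrable to order $k$.
\end{satz}

We know of no earlier example of this kind among symmetric spaces of compact type, even for $k=3$. As on the Grassmannians, the deformations commute with the complex structure, so they do not come from deformations of the latter. Our method also produces exact solutions.

\begin{satz}
\label{exact}
For every $m$ there is $c>0$ with the following property. For all sufficiently large $N$, the manifold $(\CP^1)^N$ carries at least $cN$ pairwise non-homothetic metrics $\hat g$ with
\[\Ric_{\hat g}=\hat g,\qquad\|\hat g-g\|_{C^m}\leq e^{-cN},\]
none of which is Kähler for any complex structure. They may be chosen to have volume larger than that of $g$, or smaller than that of $g$.
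\end{satz}

Thus any neighborhood in which $g$ is the only Einstein structure, or in which all Einstein metrics are Kähler, is exponentially small in the dimension.

The deformations we use are those of \cite{Koiso82}, in which one factor is warped by a first eigenfunction of another. The new point is to arrange many such warpings in a network whose obstructions cancel. In \S\ref{sec:potential} we reduce the Einstein equation to the critical point equation of a function $\Phi=\Phi_4+\Phi_6+\ldots$ which is additive under products. Networks are introduced in \S\ref{sec:networks}, and the polynomials $\Phi_4$ and $\Phi_6$ are studied in \S\ref{sec:polynomials}. In \S\ref{sec:linear} we interpret the third order obstruction as Kirchhoff's law, with conductances of either sign. Theorem~\ref{main} is proved in \S\ref{sec:order}. No higher term of $\Phi$ has to be computed there: the transfer maps along a chain of spheres generate a nilpotent group of jets, and a theorem on submonoids of such groups \cite{Shafrir} provides a chain whose transfer map is trivial. Theorem~\ref{exact} is proved in \S\ref{sec:exact}.

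We stress that $N$ depends on $k$. We do not obtain a curve of Einstein metrics on a fixed symmetric space of compact type, and we do not decide whether one exists. By Theorem~\ref{main}, a proof that none exists would have to control obstructions of unbounded order.

\section{The obstruction potential}
\label{sec:potential}

We write $\av{\cdot}$ for the mean value with respect to $\vol_g$, and $(\cdot,\cdot)$ and $\|\cdot\|$ for the corresponding $L^2$-product and norm. Laplacians are nonnegative, $\delta=-\operatorname{div}$, and $\delta^\ast$ is the symmetrized covariant derivative. The letter $C$ denotes constants independent of $N$.

\subsection{Perelman's functional}

For a metric $\hat g$ on $M$, define $\varphi$ by $e^{-\varphi}\vol_{\hat g}=\vol_g$, and set
\[\W(\hat g):=\av{\scal_{\hat g}+|d\varphi|^2_{\hat g}+2\varphi}-2N,\qquad\Sol(\hat g):=\Ric_{\hat g}+\hat\nabla d\varphi-\hat g.\]
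This is Perelman's entropy with fixed measure and scale. It is invariant under diffeomorphisms preserving $\vol_g$, and by \cite[\S1]{Per} its first variation is
\[\W'_{\hat g}(h)=-\av{\hat g(\Sol(\hat g),h)}.\]
If $\Ric_{\hat g}=\hat g$ and $\varphi$ is constant, then
\begin{equation}
\label{volume}
\Vol(\hat g)=e^{\W(\hat g)/2}\Vol(g).
\end{equation}

The linearization of $\Sol$ at $g$ is $\A=\frac12(\LL-2)-\delta^\ast\delta$. The orthogonal decomposition
\begin{equation}
\label{decomp}
\Gamma(\Sym^2T^\ast M)=\ker\delta\oplus\nabla d\,C^\infty(M)\oplus\delta^\ast(\ker d^\ast)
\end{equation}
is preserved by $\LL$. On the $\lambda$-eigenspaces of $\LL$ in the three summands, $\A$ acts by
\begin{equation}
\label{eigen}
\tfrac12(\lambda-2),\qquad-\tfrac12\lambda,\qquad0,
\end{equation}
respectively. Since $\LL$ is the Casimir operator of $\mathrm{SO}(3)^N$, its eigenvalues are even nonnegative integers. They are at least $6$ on trace-free tensors tangent to one factor, and at least $4$ on tensors mixing two factors. Hence $\K:=\ker\delta\cap\ker(\LL-2)$ consists of the tensors
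\begin{equation}
\label{kernel}
v=2\sum_jY_jg_j,\qquad Y_j=\sum_{i\neq j}f_{ij},
\end{equation}
where $f_{ij}$ is a linear function on the $i$-th sphere $S^2\subset\R^3$. We set $f_{jj}=0$. The subspace $\varepsilon(g)\subset\K$ is given by $\sum_jY_j=0$. Let $\V$ be the orthogonal complement of $\K$ in the first two summands of \eqref{decomp}.

\subsection{Reduction to finite dimensions}

We need the Lyapunov--Schmidt reduction with constants that are polynomial in $N$.

\begin{lem}
\label{reduction}
Fix $m\geq4$. On a ball of radius $N^{-C}$ in $\K\otimes\mathbb{C}$ there is a holomorphic map $y$ into the complexified $C^m$-closure of $\V$, with $\|y(v)\|_{C^m}\leq N^C\|v\|^2$, such that $\W'_{g+v+y(v)}$ vanishes on $\V$. These conditions determine the Taylor series of $y$. The map $y$ is real and equivariant under isometries, and the function
\[\Phi(v):=\W(g+v+y(v))\]
is bounded by $N^C$.
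\end{lem}
\begin{proof}
The group $G=\mathrm{SO}(3)^N$ acts simply transitively on oriented frames adapted to the factors. Components of tensors are thus functions on $G$, and covariant derivatives are given by left-invariant vector fields. Put
\[|\psi|_m:=\sum_{\pi\in\hat G}(1+\sqrt{\lambda_\pi})^m\,\dim\pi\,\|\hat\psi(\pi)\|_1,\]
where $\lambda_\pi$ is the Casimir eigenvalue and $\|\cdot\|_1$ the trace norm. For tensors, sum over the components. The norm $|\cdot|_0$ is that of the Fourier algebra, which is submultiplicative \cite{Eymard}. The same follows for $|\cdot|_m$, since $\sqrt{\lambda_{\pi''}}\leq\sqrt{\lambda_\pi}+\sqrt{\lambda_{\pi'}}$ for $\pi''\subset\pi\otimes\pi'$. Moreover $\|h\|_{C^m}\leq N^C|h|_m$ and $|\nabla h|_{m-1}\leq N^C|h|_m$, and a bounded function of $\LL$ has operator norm at most its supremum.

On the $\lambda$-eigenspace, the projections onto the last two summands of \eqref{decomp} are
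\[\Pi_1=\frac{\nabla d\,d^\ast\delta}{\lambda(\lambda-1)},\qquad\Pi_2=\frac{2\delta^\ast\delta(1-\Pi_1)}{\lambda-2},\]
read as zero if the denominator vanishes. Let $\mathcal{G}$ be the projection onto $\V$ followed by $\A^{-1}$. By \eqref{eigen}, $|\mathcal{G}h|_m\leq N^C|h|_{m-2}$.

Write the negative $L^2$-gradient of $\W$ at $g+h$ as $\A h+\mathcal{N}(h)$. It is a universal contraction of $(g+h)^{-1}$, $h$, $\nabla h$, $\nabla^2h$ and the curvature of $g$. Therefore $\mathcal{N}$ is holomorphic on $|h|_m<\frac12$, bounded by $N^C$ in $|\cdot|_{m-2}$, and vanishes to second order at $0$. The contraction principle now solves $y=-\mathcal{G}\mathcal{N}(v+y)$ with the stated properties.
\end{proof}

The antipodal map of all factors acts by $-1$ on $\K$. Hence $\Phi=\Phi_4+\Phi_6+\ldots$, where $\Phi_j$ is homogeneous of degree $j$.

\begin{lem}
\label{additive}
\begin{enumerate}[\upshape(i)]
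\item $\Phi$ is a power series with rational coefficients in the numbers $\av{f_{ij}f_{il}}$.
\item If the factors are split as $M=M'\times M''$, then $\Phi(v'+v'')=\Phi_{M'}(v')+\Phi_{M''}(v'')$ for $v'\in\K(M')$ and $v''\in\K(M'')$.
\end{enumerate}
\end{lem}
\begin{proof}
The operations in the recursion for $y$ preserve polynomial tensors with rational coefficients, and monomials on $S^2$ have rational mean values. So (i) follows from the invariance under $\mathrm{O}(3)^N$. The functional $\W$ and its gradient are additive on product metrics, and pullback from $M'$ or $M''$ respects $\K$, $\V$ and \eqref{decomp}. Thus $y(v'+v'')=y(v')+y(v'')$ by uniqueness, which gives (ii).
\end{proof}

\begin{lem}
\label{einstein}
Let $\Gamma$ be a finite group of isometries fixing no nonzero function in $\ker(\Delta-2)$.
\begin{enumerate}[\upshape(i)]
\item If $v$ is a critical point of $\Phi|_{\K^\Gamma}$ with $\|v\|\leq N^{-C}$, then $\hat g=g+v+y(v)$ is smooth, $\varphi$ is constant and $\Ric_{\hat g}=\hat g$.
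\item If $v(t)=th+O(t^2)$ is an analytic curve in $\K^\Gamma$ along which the differential of $\Phi|_{\K^\Gamma}$ is $O(t^{k+1})$, then $h\in\varepsilon(g)$ and $h$ is integrable to order $k$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), $v$ is critical for $\Phi$ by $\Gamma$-invariance. So the gradient of $\W$ at $\hat g$ has the form $\delta^\ast\alpha$, with $\alpha$ coclosed and orthogonal to the Killing forms. Such forms satisfy $\|\alpha\|_{H^1}\leq2\|\delta^\ast\alpha\|$. Invariance of $\W$ under the flow of $\alpha^\sharp$ gives
\[0=(\delta^\ast\alpha,\mathcal{L}_{\alpha^\sharp}\hat g)\geq\big(2-N^C\|\hat g-g\|_{C^1}\big)\|\delta^\ast\alpha\|^2.\]
Hence $\Sol(\hat g)=0$. By the contracted Bianchi identity, the differential of $d^\ast(\hat g^{-1}d\varphi)-2\varphi$ is a linear expression in $\Sol(\hat g)$ and its derivative, so this function is constant. But the $\Gamma$-invariant function $\varphi-\av{\varphi}$ involves only eigenvalues $\geq4$ of $\Delta$. Pairing with it shows that $\varphi$ is constant. Finally, $\hat g$ solves the overdetermined elliptic system $\Ric_{\hat g}=\hat g$, $\Delta\varphi=0$, $d\delta\hat g=0$, and is therefore smooth.

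In (ii), the same estimates give $\Sol=O(t^{k+1})$ and $d\varphi=O(t^{k+1})$ along $g+v(t)+y(v(t))$. The trace of $h$ is an invariant element of $\ker(\Delta-2)$, so it vanishes.
\end{proof}

\section{Networks of spheres}
\label{sec:networks}

\begin{defn}
A \emph{network} consists of the following data.
\begin{enumerate}[(i)]
\item A partition of the factors of $M$ into \emph{packets}. The number of spheres in a packet $P$ is its \emph{size} $n_P$.
\item A set of distinguished packets called \emph{nodes}. Each node $a$ has a \emph{rank} $r_a\in\{1,2\}$ and is divided into $r_a+1$ parts of equal size.
\item A set of \emph{arrows} $P\to a$ from packets to nodes, without oriented cycles, such that $\sum_{a:P\to a}r_a\leq3$ for every $P$.
\end{enumerate}
\end{defn}

For the arrows $P\to a$ starting at $P$, reserve mutually orthogonal coordinate subspaces $\R^{r_a}\subset\R^3$. For a sphere $i\in P$, let $x_{ia}$ be $\sqrt3$ times its projection to $\R^{r_a}$. The components of all the $x_{ia}$ are orthonormal in $L^2$. Label the parts of $a$ by the unit vectors pointing to the vertices of a regular simplex in $\R^{r_a}$, and let $e_j$ be the label of the part containing the sphere $j\in a$. Given real numbers $c_{Pa}$, define $v\in\K$ by
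\begin{equation}
\label{ansatz}
f_{ij}:=c_{Pa}\,e_j\cdot x_{ia}\qquad\text{if }i\in P,\ j\in a,\ P\to a,
\end{equation}
and $f_{ij}:=0$ otherwise. We call $w_{Pa}:=2n_ac_{Pa}^2$ the \emph{load} of the arrow, and we put
\begin{equation}
\label{sigma}
S_P:=\sum_{a:P\to a}w_{Pa},\qquad\sigma_a:=\frac1{2n_a}\sum_{P:P\to a}n_Pw_{Pa}.
\end{equation}
Then $\av{Y_j^2}=\sigma_a$ for $j\in a$. We set $\sigma_P=0$ if $P$ is not a node.

\begin{lem}
\label{local}
\begin{enumerate}[\upshape(i)]
\item The tensors \eqref{ansatz} form the space $\K^\Gamma$ for a group $\Gamma$ as in Lemma~\ref{einstein}.
\item On this space, $\Phi_{2j}$ is a rational polynomial of degree $j$ in the loads. The coefficient of a monomial depends only on the subnetwork formed by its arrows and their end packets, and it vanishes unless this subnetwork is connected.
\end{enumerate}
\end{lem}
\begin{proof}
For each node $a$, let the symmetry group of the simplex act on all the $x_{ia}$ and simultaneously permute the parts of $a$. Let $\Gamma$ be generated by these groups, the reflections in unreserved coordinates, and the permutations within each part of a node and within each other packet. Every linear function averages to zero under $\Gamma$. In an invariant element of $\K$, the variable $x_{ia}$ can occur in $Y_j$ only for $j\in a$, and then only through $e_j\cdot x_{ia}$. Its coefficient depends only on the packets of $i$ and $j$. Conversely, \eqref{ansatz} is invariant. This proves (i), and (ii) follows from Lemma~\ref{additive} by setting all other loads to zero.
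\end{proof}

We record some elementary integrals. If $x,x'$ are $\sqrt3$ times orthogonal coordinates of $S^2$, then $|dx|^2=3-x^2$, $\av{x^4}=\frac95$ and $\av{x^2x'^2}=\frac35$. The functions $q_{ia}:=|x_{ia}|^2/r_a$ therefore satisfy
\begin{equation}
\label{moments}
\av{q_{ia}}=1,\qquad\av{(3-q_{ia})(3-q_{ib})}=\frac{18}5+\frac{6}{5r_a}\delta_{ab}.
\end{equation}

\section{The first two obstruction polynomials}
\label{sec:polynomials}

\subsection{The solution to second order}

Consider metrics $\hat g=\sum_je^{2u_j}g_j$ with $u_j\in C^\infty(M)$ and $\sum_ju_j=0$, so that $\varphi=0$. Let $d_i$ and $\nabla_i$ denote differentiation along the $i$-th factor. In isothermal coordinates $\hat g$ is diagonal, and the classical formulas for orthogonal coordinates \cite[\S37]{Eisenhart} give
\begin{equation}
\label{ricci}
\begin{aligned}
\tfrac12\tr_{\hat g}\Ric_{jj}&=e^{-2u_j}\Big(1-\sum_{l\neq j}|d_ju_l|^2\Big)+\sum_{i\neq j}d_i^\ast(e^{-2u_i}d_iu_j),\\
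(\Ric_{jj})_0&=2\Big(\nabla_jd_ju_j-2\,d_ju_j\otimes d_ju_j-\sum_{l\neq j}d_ju_l\otimes d_ju_l\Big)_0,\\
\Ric_{ij}&=d_id_j(u_i+u_j)-2\sum_ld_iu_l\otimes d_ju_l-2\,d_iu_j\otimes d_ju_i\qquad(i\neq j).
\end{aligned}
\end{equation}
Here $\Ric_{ij}$ are the blocks of $\Ric_{\hat g}$, and the subscript $0$ denotes the trace-free part. With $V(u):=e^{-2u}+2u-1$, it follows that
\begin{equation}
\label{Wdiag}
\W(\hat g)=2\sum_j\Big\langle V(u_j)-e^{-2u_j}\sum_{l\neq j}|d_ju_l|^2\Big\rangle.
\end{equation}

For $v$ as in \eqref{ansatz}, define $A_j:=-\frac12\sum_l|df_{jl}|^2$, $B_j:=\sum_lf_{jl}(Y_l-f_{jl})$ and
\[U_j:=A_j+B_j+\frac12\sum_i|df_{ij}|^2-2\sum_{i<i'}f_{ij}f_{i'j}+2\sum_iY_if_{ij}.\]
Note that $\sum_jU_j=0$, and that $A_j=-\frac14\sum_aw_{Pa}(3-q_{ja})$ for $j\in P$.

\begin{lem}
\label{second}
The metrics $g_t:=\sum_je^{2(tY_j+t^2U_j)}g_j$ satisfy $\Ric_{g_t}-g_t=t^3Z+O(t^4)$ for some tensor $Z$.
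\end{lem}
\begin{proof}
The terms of first order vanish. As there are no oriented cycles, $f_{ij}\neq0$ implies $f_{ji}=0$. Put $\Delta'=\sum_{i\neq j}\Delta_i$. At second order, the first line of \eqref{ricci} requires
\[(\Delta'-2)U_j+2Y_j^2+2A_j-4\sum_iY_if_{ij}=0.\]
This holds because $(\Delta-2)|df|^2=-4f^2$ for linear $f$, while $\Delta'$ has the eigenvalues $0,2,4,4$ on $A_j$, $B_j$, $f_{ij}f_{i'j}$, $Y_if_{ij}$. The second line vanishes because $U_j-\frac12\sum_lf_{jl}^2$ is affine on the $j$-th sphere. The third vanishes because $d_id_jU_j=\sum_ldf_{il}\otimes df_{jl}$.
\end{proof}

We write $[t^j]$ for Taylor coefficients, and $Z_\lambda$ for the components of $Z$ in the eigenspaces of $\LL$.

\begin{lem}
\label{coefficients}
We have $\Phi_4(v)=[t^4]\W(g_t)$. If $v$ is a critical point of $\Phi_4$, then $Z_0=Z_2=0$ and
\begin{equation}
\label{phi6}
\Phi_6(v)=[t^6]\W(g_t)+\sum_{\lambda>2}\frac{\|Z_\lambda\|^2-\frac12\|\tr Z_\lambda\|^2}{\lambda-2}.
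\end{equation}
\end{lem}
\begin{proof}
Order by order, volume-preserving diffeomorphisms $\mathrm{id}+O(t^2)$ move $g_t$ into $g+\K+\V$. By Lemma~\ref{second}, the result has the form $g+v(t)+y(v(t))+t^3z(t)$ with $z(t)\in\V$. The tensor $[t^2]g_t$ is even under the antipodal map, so $v(t)=tv+O(t^3)$. Since $\W'$ vanishes on $\V$ at $g+v(t)+y(v(t))$, we obtain with $z=z(0)$
\[\W(g_t)=\Phi(v(t))-\tfrac12t^6(\A z,z)+O(t^7).\]
This proves the first claim. If $v$ is critical, then $\Phi(v(t))=t^6\Phi_6(v)+O(t^7)$, and $Z=\A z\in\V$ by the proof of Lemma~\ref{einstein}. The component $Z_0$ vanishes since $Z$ is odd under the antipodal map. The component $Z_2$ is the Hessian of a $\Gamma$-invariant linear function, so it vanishes too. By the Bianchi identity $\delta Z=-\frac12d\tr Z$, the Hessian part of $Z_\lambda$ is $\nabla d\psi$ with $2(\lambda-1)\psi=-\tr Z_\lambda$. Now \eqref{eigen} and $\|\nabla d\psi\|^2=\lambda(\lambda-1)\|\psi\|^2$ show that $\frac12(Z,\A^{-1}Z)$ is the sum in \eqref{phi6}.
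\end{proof}

\subsection{The quartic term}

\begin{prop}
\label{quartic}
With $\kappa_a:=\frac2{n_a}+\frac3{10r_a}$, we have
\[\Phi_4=8\sum_an_a\sigma_a^2+\sum_Pn_P\Big(8\sigma_PS_P-\frac9{10}S_P^2-\sum_a\kappa_aw_{Pa}^2\Big).\]
In particular $\partial\Phi_4/\partial w_{Pa}=2n_P(Lw)_{Pa}$, where
\begin{equation}
\label{L}
(Lw)_{Pa}:=4\sigma_a+2S_a+4\sigma_P-\tfrac9{10}S_P-\kappa_aw_{Pa}.
\end{equation}
\end{prop}
\begin{proof}
Let $\W_j$ be the part of \eqref{Wdiag} of degree $j$ in $u$. Lemma~\ref{second} implies $\W_3'(Y)U=-2\W_2(U)$, and so $\Phi_4=\W_4(Y)-\W_2(U)$. Put $s_{ij}=\av{f_{ij}^2}$, and let $\sigma_j,S_j$ refer to the packet of the sphere $j$. This sphere contributes
\[4\sigma_j^2-\frac85\sum_is_{ij}^2-4\sigma_jS_j\]
to $\W_4(Y)$, and it contributes $2\av{U_j(\Delta'-2)U_j}$ to $-\W_2(U)$. The component of $U_j$ in $\ker\Delta'$ is $\sigma_j+A_j$, and $\av{A_j}=-S_j/2$. The components with eigenvalues $4$ and $6$ have the squared norms
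\[4\sum_{i<i'}s_{ij}s_{i'j}+4\sum_i\sigma_is_{ij}\qquad\text{and}\qquad\frac15\sum_is_{ij}^2.\]
Adding up, we find
\[\Phi_4=\sum_j\Big(16\sum_{i<i'}s_{ij}s_{i'j}+8\sigma_jS_j-4\av{A_j^2}\Big).\]
It remains to insert $s_{ij}=w_{Pa}/(2n_a)$ and \eqref{moments}.
\end{proof}

\begin{bem}
By Lemma~\ref{einstein}, every positive solution of $Lw=0$ gives a deformation which is integrable to fourth order. A single arrow from a packet of size $7$ to a node of rank one and size $10$ has $L=0$. So one may take $N(4)=17$.
\end{bem}

\subsection{The sextic term}

An \emph{edge} is a packet which is not a node and has exactly two outgoing arrows. Consider a network consisting only of edges and of nodes without outgoing arrows. The \emph{degree} $d_a$ of a node is the total size of the edges at $a$. By \eqref{L}, the constant load $w=1$ solves $Lw=0$ if and only if
\begin{equation}
\label{balanced}
d_a=1+\tfrac{21}{20}n_a\quad\text{for }r_a=1,\qquad d_a=1+\tfrac{39}{40}n_a\quad\text{for }r_a=2.
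\end{equation}
In this case we speak of a \emph{balanced graph}.

\begin{prop}
\label{sextic}
For a balanced graph,
\[\Phi_6(1)=\sum_i\gamma_i-\sum_{a:r_a=2}\frac4{n_a}\binom{d_a}3,\]
where $i$ runs through the spheres lying in edges. The numbers $\gamma_i$ are bounded by an absolute constant. If both ends of the edge containing $i$ have rank one and sufficiently large size, then $\gamma_i\geq16$.
\end{prop}
\begin{proof}
Let $i,i',i''$ denote spheres in edges and $j$ spheres in nodes. The numbers $\sigma_a=d_a/(2n_a)$ are bounded. By \emph{the limit} we mean that the nodes in question have rank one and size tending to infinity, so that $\sigma_a\to\sigma:=\frac{21}{40}$. We have $Y_i=0$ and $U_i=A_i+B_i$, where
\[A_i=-\frac14\sum_a(3-q_{ia}),\qquad B_i=\sum_a\frac1{2r_a}\sum_{i'\neq i}x_{ia}\cdot x_{i'a},\]
and $a$ runs through the two ends of the edge of $i$. Expanding \eqref{Wdiag} and \eqref{ricci} gives
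\begin{align*}
[t^6]\W(g_t)&=\sum_i\Big\langle8A_iU_i^2-\frac83U_i^3+4U_i\sum_{i'\neq i}|d_iU_{i'}|^2+4U_i\sum_j|d_iU_j|^2\Big\rangle+2\sum_j\av{V_j},\\
Z&=\sum_jJ_jg_j+Z',\qquad Z':=-2\sum_j(dY_j\otimes dU_j+dU_j\otimes dY_j),
\end{align*}
where
\begin{align*}
V_j&:=-\tfrac43U_j^3+4Y_j^2U_j^2-\tfrac43Y_j^4U_j+\tfrac4{45}Y_j^6,\\
J_j&:=4Y_jU_j-\tfrac43Y_j^3-2\textstyle\sum_id_i^\ast(U_i\,df_{ij}).
\end{align*}
In \eqref{phi6}, the $\lambda$-component of $J_j$ contributes $2\|J_{j,\lambda}\|^2/(\lambda-2)\geq0$. The terms involving $Z'$ and $\tr Z$ are treated last. We sort functions by their \emph{type}, i.e.~their degrees as spherical harmonics on the individual spheres.

(a) Since $B_i$ is odd and $A_i$ is even on the $i$-th sphere, $\av{8A_iU_i^2-\frac83U_i^3}=\frac{16}3\av{A_i^3}$. This lies in $[-18,0]$, because $-\frac32\leq A_i\leq0$.

(b) By the same parity argument and \eqref{moments},
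\[4\Big\langle U_i\sum_{i'\neq i}|d_iU_{i'}|^2\Big\rangle=\sum_a\frac{d_a-1}{r_a}\av{A_i(3-q_{ia})}=-\sum_a\frac{d_a-1}{r_a}\Big(\frac95+\frac3{10r_a}\Big).\]

(c) Write $f=f_{ij}$ and $Y'=Y_j-f$. Then $d_iU_j=-(f+2Y')df$, so
\[4\sum_{j\in a}\av{U_i|d_iU_j|^2}=4\sum_{j\in a}\big\langle\big(A_i(f^2+4Y'^2)+4B_ifY'\big)|df|^2\big\rangle.\]
This is bounded, and its limit is $8\sigma\cdot(-\frac{21}{10})+4\sigma\cdot\frac65=-12\sigma$.

(d) Let ${}^\circ$ denote the part of degree two on the $i$-th sphere. The part of $J_j$ of type $(2,1)$ with degree two on this sphere is $-14(f^2)^\circ Y'-6(fB_i)^\circ$, and it has $\lambda=8$. It contributes
\[\frac13\sum_j\|14(f^2)^\circ Y'+6(fB_i)^\circ\|^2.\]
Linear functions $x,x'$ of norm one on $S^2$ satisfy $\|(xx')^\circ\|^2=\frac35+\frac15\av{xx'}^2$. Therefore
\[12\sum_j\|(fB_i)^\circ\|^2=12\sum_a\frac{d_a-1}{4r_a}\Big(\frac35+\frac1{10r_a}\Big),\]
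which cancels (b) exactly. The other two terms of the square are bounded, and they are nonnegative in rank one. The part of the $J_j$ of type $(3)$ on the $i$-th sphere also makes a bounded nonnegative contribution.

(e) The remaining part of $J_j$ is $-32\sum_{i<i'<i''}f_{ij}f_{i'j}f_{i''j}$, with $\lambda=6$. Together with $V_j$, it contributes for each $j\in a$ the bounded amount
\[2\av{V_j}+512\binom{d_a}3(2n_a)^{-3}.\]
In the limit, the moments of $(Y_j,U_j)$ tend to those of $(Y,2\sigma-Y^2)$, where $Y$ is a centered Gaussian of variance $\sigma$. Hence $\av{V_j}\to(\frac43+28+12+\frac43)\sigma^3=\frac{128}3\sigma^3$, and the amount above tends to $\frac{512}3\sigma^3$. We distribute its sum over $j\in a$ evenly among the $d_a$ adjacent spheres $i$. Each share is bounded and has the limit $\frac{256}3\sigma^2$.

(f) In $Z'$ and $\tr Z$, the terms linear in $e_j$ cancel when summed over a node. In rank one the cubic terms cancel as well. A node $a$ of rank two leaves $O(d_a^2)$ orthogonal terms of types $(2,1)$ and $(3)$, each of squared norm $O(1/n_a)$. These give a bounded amount per adjacent sphere. For the type $(1,1,1)$, fix three adjacent spheres and put $\psi=2\sum_{j\in a}f_{ij}f_{i'j}f_{i''j}$. Then $\|\psi\|^2=1/(8n_a)$. The corresponding part of $\tr Z$ is $-32\psi$. That of $Z'$ is four times the mixed part of $\nabla d\psi$ and has squared norm $384\|\psi\|^2$. The contribution to \eqref{phi6} is thus $\frac14(384-512)\|\psi\|^2=-4/n_a$. No sphere is adjacent to two nodes of rank two, so there are no cross terms.

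This proves the formula with bounded $\gamma_i$. In the limit, (a), (c) and (e) give
\[\liminf\gamma_i\geq-18+2\Big(\frac{256}3\sigma^2-12\sigma\Big)=16.44.\qedhere\]
\end{proof}

\begin{defn}
\label{star}
Let $z\geq1$ be an integer. A \emph{positive leaf} is a node of rank one and size $20z$ with a single edge, of size $21z+1$. A \emph{negative leaf} is a node of rank two and size $840z$ with a single edge, of size $819z+1$. A \emph{star} consists of a node of rank one, its \emph{hub}, joined to $l$ equal leaves. The hub has further edges of total size $d$, where $(l,d)=(15,70)$ or $(14,8)$. Its degree is then congruent to $1$ modulo $21$, and its size is fixed by \eqref{balanced}.
\end{defn}

All nodes of a star satisfy \eqref{balanced}. If $z\to\infty$ in some stars of the same sign while the rest of a balanced graph is fixed, Proposition~\ref{sextic} shows that
\begin{equation}
\label{signs}
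\Phi_6(1)\to+\infty\ \text{ for positive leaves},\qquad\Phi_6(1)\to-\infty\ \text{ for negative leaves}.
\end{equation}

\section{Conductances}
\label{sec:linear}

To solve $Lw=\beta$, we treat the $\sigma_a$ as additional unknowns subject to \eqref{sigma}. Let an edge $P$ join two nodes $a,b$ without outgoing arrows, and put $\alpha_a=\frac9{10}+\kappa_a$. For $\beta=0$, its two equations read
\begin{equation}
\label{edge}
4\sigma_a=\alpha_aw_{Pa}+\tfrac9{10}w_{Pb},\qquad4\sigma_b=\tfrac9{10}w_{Pa}+\alpha_bw_{Pb}.
\end{equation}
They determine the loads from $\sigma_a,\sigma_b$, and the same holds for any $\beta$. Fix a positive solution $(w^0,\sigma^0)$ of \eqref{edge}. We call $\xi_a:=\sigma_a/\sigma_a^0$ the \emph{voltage} at $a$, and $I_{Pa}:=n_P\sigma_a^0(w_{Pa}-\xi_aw^0_{Pa})$ the \emph{current} leaving $a$. Solving \eqref{edge} yields
\begin{equation}
\label{ohm}
I_{Pa}=-I_{Pb}=K(\xi_a-\xi_b),\qquad K=\frac{\frac{18}5n_P\sigma_a^0\sigma_b^0}{\alpha_a\alpha_b-\frac{81}{100}}>0.
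\end{equation}
For general $\beta$, the load $w_{Pa}$ changes by a bounded linear combination of $\beta_{Pa}$ and $\beta_{Pb}$. If $(w^0,\sigma^0)$ satisfies \eqref{sigma} at $a$, then \eqref{sigma} says that the currents leaving $a$ add up to zero.

We shall also need a negative conductance $K$. Let $H,H'$ be nodes of rank one and of equal size, without outgoing arrows. A \emph{negative link} between them is the configuration
\[H\longleftarrow P\longrightarrow a\longrightarrow b\longleftarrow a'\longleftarrow P'\longrightarrow H',\]
where $P,P'$ are edges of size $35$, and $a,a',b$ are nodes of rank one with $n_a=n_{a'}=88$ and $n_b=255500$.

\begin{lem}
\label{negative}
For any $\beta$, the six equations of a negative link determine its loads from $\sigma_H$ and $\sigma_{H'}$. For $\beta=0$ and $4\sigma_H^0=4\sigma_{H'}^0=\alpha_H+\frac9{10}$, the solution $w^0$ is $\frac{73}{110}$ on the two middle arrows and $1$ on the others. Relative to it, the solutions with $\beta=0$ satisfy $I_{PH}=-I_{P'H'}=K(\xi_H-\xi_{H'})$ with $K<0$.
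\end{lem}
\begin{proof}
Let $w_1,w_2,w_3$ be the loads of the three arrows on the left. By \eqref{L}, the homogeneous equations are
\begin{gather*}
4\sigma_H=\alpha_Hw_1+\tfrac9{10}w_2,\qquad\tfrac{35}{44}w_2+2w_3=\tfrac9{10}w_1+\big(\tfrac65+\tfrac1{44}\big)w_2,\\
\tfrac{176}{n_b}(w_3+w_3')+\tfrac{35}{44}w_2=\big(\tfrac65+\tfrac2{n_b}\big)w_3,
\end{gather*}
together with their mirror images. In the symmetric part, $350/n_b=1/730$ gives $w_3=\frac{73}{110}w_2$, and then $w_1=w_2=\xi_H$. In the antisymmetric part, $w_3=\theta w_2$ with $0.66<\theta<\frac{73}{110}$. The second equation then gives $w_1=\eta w_2$ with $\eta=1-\frac{20}9(\frac{73}{110}-\theta)\in(0,1)$. The first gives $w_1=\eta'\xi_H$, where
\[\eta'=\frac{\alpha_H+\frac9{10}}{\alpha_H+\frac9{10\eta}}\in(0,1).\]
Both parts are uniquely solvable, and $K=\frac{35}2\sigma_H^0(\eta'-1)<0$.
\end{proof}

\section{Integrability to arbitrary order}
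\label{sec:order}

Throughout this section we fix $k\geq2$.

\subsection{Transfer maps}

We use stars with $(l,d)=(15,70)$. The star with positive leaves and $z=1$ is called \emph{standard}, and so is an edge of size $35$ between two standard hubs. A \emph{chain} is a doubly infinite sequence of stars in which consecutive hubs are joined by an edge of size $35$ or, if both are standard, possibly by a negative link. A \emph{ring} is a finite cyclic arrangement of the same kind.

In both cases there is a positive solution $w^0$ of $Lw=0$, equal to $1$ except in the middle of the negative links. On a chain, the partial derivatives of $\Phi$ are well-defined formal power series by Lemma~\ref{local}. The critical point equation takes the form
\begin{equation}
\label{critical}
Lw+Q(w)=0,
\end{equation}
where $Q$ has rational coefficients and starts with quadratic terms. Each homogeneous part of $Q$ has finite range along the chain.

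At a standard edge, with arrows $e$ pointing left and $e'$ pointing right, we call
\[(x,p):=(w_e,\,w_{e'}-w_e)\]
the \emph{data} of $w$. For every $\beta$, the equation $Lw=\beta$ has a unique solution with given data. Indeed, the data determine the voltages of the two adjacent hubs. The voltage of a hub determines the loads in its star, and then \eqref{sigma} determines the current into the next connection. Since $K\neq0$, this gives the next voltage, and so on. For $\beta=0$, the leaves draw no current, and the current along the chain is constant. By \eqref{ohm}, the data at a later standard edge are then
\begin{equation}
\label{shear}
(x+Rp,\,p),\qquad R=c_0\sum K^{-1}.
\end{equation}
The sum runs over the connections in between, including one of the two standard edges, and $c_0>0$ is a fixed rational number.

Solving degree by degree, we obtain a unique formal solution $w(x,p)$ of \eqref{critical} with given data and without constant term. It has rational coefficients. Passing to the data at a later standard edge defines a formal diffeomorphism of the plane. By the finite range property, there is a number $D=D(k)>k+1$ such that its $k$-jet depends only on the part of the chain between the two edges and on $D$ further stars on either side.

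A \emph{block} is a finite piece of a chain, cut out through the middle of two standard edges, which begins and ends with $D$ standard stars joined by standard edges. In a chain made of blocks, each block thus has a well-defined $k$-jet $T$, its \emph{transfer map}. Concatenation of blocks corresponds to composition. We write
\[T(x,p)=\big(x+R(T)p+\ldots,\ p+F(T)x^2+\ldots\big),\]
where $F(T)$ is the coefficient of $x^2$ in the second component. The pair $(R,F)$ is additive under composition of jets whose linear part has the form \eqref{shear}.

\begin{lem}
\label{transfer}
\begin{enumerate}[\upshape(i)]
\item If $D$ is large enough, all transfer maps preserve the $(k-1)$-jet of one rational area form.
\item $F(T)=\frac1{21}\Phi_6(w^0)$, where $\Phi_6$ refers to the ring obtained by closing up the block.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(\Phi_{ee'})$ be the Hessian of $\Phi$ with respect to the loads, evaluated at $w(x,p)$. Cut the chain into a left and a right half, and put
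\[\Omega:=\sum_{e\text{ left},\ e'\text{ right}}\Phi_{ee'}\,dw_e\wedge dw_{e'}.\]
This sum is finite in each degree. The Hessian is symmetric, and $\sum_{e'}\Phi_{ee'}dw_{e'}=0$ by differentiating \eqref{critical}. Hence $\Omega$ does not change when an arrow is moved across the cut. Now cut through a standard edge and express $\Omega$ in the data there. Its jet depends only on a bounded neighborhood of the cut, so it is the same at all ends of blocks. By Proposition~\ref{quartic}, the only entry across the cut at $w=0$ is $-\frac95\cdot35=-63$. Thus $\Omega(0)=-63\,dx\wedge dp$, which proves (i).

For (ii), write $w(x,0)=xw^0+x^2w^1+\ldots$ and let $\mathcal{H}$ be the Hessian of $\Phi_4$ in the loads. Then $\mathcal{H}w^0=0$ and $\mathcal{H}w^1=-\operatorname{grad}\Phi_6(w^0)$. Multiply the last equation by $w^0$ and sum over the arrows of the block. By the symmetry of $\mathcal{H}$, only the terms at the two cuts remain on the left, and they give $-63F(T)$. By Euler's identity, the right side is $-3\Phi_6(w^0)$.
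\end{proof}

\subsection{A block with trivial transfer map}

We use the following result of Shafrir \cite[Thm.~2]{Shafrir}; see also \cite{BCM}.

\begin{prop}
\label{monoid}
Let $\Lambda$ be a finitely generated nilpotent group and $\Sigma\subset\Lambda$ a submonoid. If $\Sigma[\Lambda,\Lambda]$ is a subgroup of finite index in $\Lambda$, then so is $\Sigma$.
\end{prop}

\begin{prop}
\label{identity}
There is a block whose transfer map is the $k$-jet of the identity.
\end{prop}
\begin{proof}
By a rational change of coordinates tangent to the identity, we may make the area form of Lemma~\ref{transfer} constant. This does not affect $R$ and $F$. The transfer maps are then rational points of the unipotent group with Lie algebra
\[\mathfrak{n}=\Q p^2\oplus\bigoplus_{j=3}^{k+1}\Sym^j\Q^2,\]
equipped with the truncated Poisson bracket. Repeated brackets of $x^3$ with $p^2$ span the cubics, and $\{\Sym^3,\Sym^j\}=\Sym^{j+1}$. So $\mathfrak{n}$ is generated by $p^2$ and $x^3$, and $(R,F)$ is the abelianization map of this group.

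Take a block of standard stars with so many negative links that its transfer map $T_0$ has $R(T_0)<0$. Next, take blocks without negative links which consist of $2D$ standard stars and one middle star with parameter $z$. Let $T_\pm$ be their transfer maps, according to the sign of the leaves of the middle star. By \eqref{ohm}, the numbers $R(T_\pm)$ are positive and bounded in $z$. By \eqref{signs} and Lemma~\ref{transfer}, $F(T_\pm)\to\pm\infty$ as $z\to\infty$. For large $z$, the origin therefore lies in the interior of the triangle spanned by the images of $T_0,T_+,T_-$ in $\Q^2$. In particular, these images satisfy a linear relation with positive integer coefficients.

Let $\Sigma$ be the monoid and $\Lambda$ the group generated by $T_0,T_+,T_-$. The logarithms of these elements generate $\mathfrak{n}$. Hence $\mathfrak{n}$ is the rational Mal'cev algebra of $\Lambda$, and $(R,F)$ has finite kernel on $\Lambda/[\Lambda,\Lambda]$, cf.~\cite[Ch.~II]{Raghunathan}. A multiple of the positive relation thus holds in $\Lambda/[\Lambda,\Lambda]$, which implies $\Sigma[\Lambda,\Lambda]=\Lambda$. By Proposition~\ref{monoid}, $\Sigma$ is a group. So $T_0^{-1}\in\Sigma$, and some nonempty concatenation of the three blocks has trivial transfer map.
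\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Repeat the block of Proposition~\ref{identity} periodically. On the resulting chain, the formal solution $w(x,0)$ is periodic modulo $x^{k+1}$. Its truncation $w(x)=xw^0+O(x^2)$ therefore descends to the ring obtained by closing up the block, where it solves \eqref{critical} modulo $x^{k+1}$. Since $w^0$ is positive, the functions
\[c_{Pa}(t):=t\sqrt{\frac{w_{Pa}(t^2)}{2n_at^2}}\]
are real analytic near $t=0$. They define a curve in $\K^\Gamma$ with nonzero initial velocity $h$, along which the differential of $\Phi|_{\K^\Gamma}$ is $O(t^{2k+2})$. By Lemma~\ref{einstein}, $h$ is integrable to order $k$. Let $N(k)$ be the number of spheres in the ring. For larger $N$, take the product with round spheres.
\end{proof}

\section{Einstein metrics near the symmetric metric}
\label{sec:exact}

We now build a network on which $Lw=0$ fails to have a positive solution by an exponentially small amount. The error is then balanced against $\Phi_6$.

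\subsection{A network with a long tail}

Take a star with $(l,d)=(14,8)$ and hub $H$. Attach to it the path
\[H\overset{8}{\text{------}}a\overset{56}{\text{------}}b\overset{8}{\text{------}}a_0\overset{35}{\text{------}}a_1\overset{35}{\text{------}}\cdots\overset{35}{\text{------}}a_\ell.\]
The labels are the sizes of the edges, and all new nodes have rank one and size $60$. Finally, add a packet $P_\ast$ of size $32$ or $33$ with a single arrow to $a_\ell$.

Put $\rho=\frac79$. Let $w^0=1$ on all edges to the left of $a_0$, and define $\sigma^0$ on the nodes there by \eqref{sigma}. On the edge between $a_{j-1}$ and $a_j$, let $w^0$ be $\frac85\rho^{j-1}$ on the left arrow and $\frac8{35}\rho^j$ on the right arrow. Let $w^0=\frac{64}{37}\rho^\ell$ on the arrow from $P_\ast$, and let $\sigma^0_{a_j}=\frac8{15}\rho^j$. The new nodes have $\alpha=\frac{37}{30}$, and
\[37\cdot\tfrac85+27\cdot\tfrac8{35}\rho=27\cdot\tfrac85\rho^{-1}+37\cdot\tfrac8{35}=35\big(\tfrac85+\tfrac8{35}\big)=64.\]
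Hence $(w^0,\sigma^0)$ satisfies the equations of all arrows, and it satisfies \eqref{sigma} at all nodes except $a_\ell$. At $a_\ell$, equation \eqref{sigma} says that a current $K_\ast\xi_{a_\ell}$ leaks out of the network, where
\[K_\ast=\tfrac8{15}\rho^{2\ell}\big(\tfrac{64}{37}n_{P_\ast}-56\big).\]
The bracket is $-\frac{24}{37}$ or $\frac{40}{37}$, so we may choose the sign of $K_\ast$. By \eqref{ohm}, the edge between $a_{j-1}$ and $a_j$ has conductance $K_j=\frac{243}2\cdot\frac8{15}\rho^{2j}$. The sums $R_j:=\sum_{i\leq j}K_i^{-1}$ therefore satisfy
\begin{equation}
\label{leak}
R_j=O(\rho^{-2j}),\qquad|K_\ast|R_\ell<\tfrac1{40}.
\end{equation}

Let $\chi$ be $1$ on the arrows ending at $a_0$ and $0$ on all others. We use the maximum norm on loads. Constants may depend on the star, but not on $\ell$.

\begin{lem}
\label{pinned}
For all $\tau$ and $\beta$, the system
\[Lw=\beta+\theta\chi,\qquad\sigma_{a_0}-\tfrac14\theta=\tfrac8{15}\tau\]
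has a unique solution $(w,\theta)$. It has the form $\tau(\bar w,\mu)+O(|\beta|)$. Here $\mu$ has the sign of $K_\ast$, and $|\mu|\asymp\rho^{2\ell}$. Moreover $\bar w=1$ to the left of $a_0$, and $\frac12w^0\leq\bar w\leq2w^0$ everywhere.
\end{lem}
\begin{proof}
Replace $\sigma_{a_0}$ by $\sigma_{a_0}-\theta/4$ in the equations of the arrows. We obtain Kirchhoff's equations on a tree with prescribed voltage $\tau$ at $a_0$. Equation \eqref{sigma} at $a_0$ then says that the total current leaving $a_0$ is $16\theta$.

For $\beta=0$ and $\tau=1$, the voltage is $1$ to the left of $a_0$. The current along the tail is $16\mu=K_\ast/(1+K_\ast R_\ell)$, and $\xi_{a_j}=1-16\mu R_j$. By \eqref{leak}, the voltages differ from $1$ by less than $0.03$. The current changes the loads by less than $0.04\rho^\ell$, whereas $w^0\geq\frac8{35}\rho^\ell$. This gives the claims on $\bar w$ and $\mu$.

For $\tau=0$, the term $\beta$ acts as a current source of size $O(\rho^j|\beta|)$ at $a_j$. Without the leak, the current in the $j$-th edge is $O(\rho^j|\beta|)$, so that $\xi_{a_j}=O(\rho^{-j}|\beta|)$. The leak changes this voltage by $-R_jK_\ast\xi_{a_\ell}$. By \eqref{leak}, this preserves unique solvability and the bound. Hence $\theta$ and the loads on the tail are $O(|\beta|)$. The rest is a fixed finite tree with positive conductances.
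\end{proof}

\begin{lem}
\label{head}
If the parameter $z$ of the star is large enough, then $|\Phi_6(\bar w)|\asymp1$ uniformly in $\ell$, and $\Phi_6(\bar w)$ has the sign of the leaves.
\end{lem}
\begin{proof}
Let $X(z)$ be the sum of the monomials of $\Phi_6(\bar w)$ that involve a packet of the star. By Lemma~\ref{local}, they do not reach the node $b$, so all their loads equal $1$. The remaining monomials have a sum which is bounded independently of $z$ and $\ell$, because the loads decay geometrically. Now replace $a_0$ and everything to its right by a second copy of the star. This gives a balanced graph with $\Phi_6(1)=2X(z)+O(1)$. By \eqref{signs}, $X(z)\to\pm\infty$.
\end{proof}

\subsection{The critical point}

\begin{proof}[Proof of Theorem~\ref{exact}]
Fix a star as in Lemma~\ref{head}, and choose $n_{P_\ast}$ such that $\mu$ and $\Phi_6(\bar w)$ have opposite signs. The network has $N_\ell=95\ell+O(1)$ spheres. By Lemma~\ref{reduction}, $\Phi$ is a holomorphic function of the loads on a polydisc of radius $\ell^{-C}$, and it is bounded there by $\ell^C$. Cauchy's estimates, Lemma~\ref{pinned} and the contraction principle give, for $|\tau|\leq\ell^{-C}$, a continuous family of solutions of
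\[Lw+Q(w)=\theta(\tau)\chi,\qquad w=\tau\bar w+O(\ell^C\tau^2).\]

The operator $L$ is symmetric for the product $[w,w']:=\sum2n_Pw_{Pa}w'_{Pa}$, and $L\bar w=\mu\chi$. Taking the product with $\bar w$, we find
\[\theta(\tau)[\chi,\bar w]=\mu\tau[\chi,\bar w]+3\tau^2\Phi_6(\bar w)+O\big(\ell^C\tau^2(|\mu|+|\tau|)\big).\]
Here $[\chi,\bar w]=240\,\sigma_{a_0}(\bar w)=128+60\mu$. For large $\ell$, the intermediate value theorem gives a zero $\tau>0$ of $\theta$ with $\tau\asymp\rho^{2\ell}$. All entries of $\bar w$ are at least $\frac4{35}\rho^\ell$, which is much larger than $\ell^C\tau$. So the loads $w$ are positive, and they come from a real critical point $v\in\K^\Gamma$ of $\Phi$. By Lemmas~\ref{reduction} and \ref{einstein}, we obtain a metric $\hat g$ with
\[\Ric_{\hat g}=\hat g,\qquad\|\hat g-g\|_{C^m}\leq\ell^C\rho^\ell.\]

At the critical point, Euler's identity gives $2\Phi_4(w)+3\Phi_6(w)=O(\ell^C\tau^4)$. Therefore
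\[\W(\hat g)=\Phi(w)=-\tfrac12\tau^3\Phi_6(\bar w)+O(\ell^C\tau^4).\]
By \eqref{volume}, the ratio $\Vol(\hat g)/\Vol(g)$ differs from $1$ by an amount comparable to $\rho^{6\ell}$. It is smaller than $1$ for positive leaves and larger than $1$ for negative leaves.

Given a large $N$, carry this out for all $\ell$ with $N/2\leq N_\ell\leq N$, and take the product with $N-N_\ell$ round spheres. If $\ell$ is restricted to an arithmetic progression with a sufficiently large fixed step, the volumes are pairwise different. This yields at least $cN$ non-homothetic Einstein metrics within distance $e^{-cN}$ of $g$.

Finally, suppose that one of them is Kähler. Since $M$ is spin, the first Chern class is $c_1=2\sum_ik_i\omega_i$, where the $k_i$ are integers and the $\omega_i$ are the standard generators of $H^2(M,\mathbb{Z})$. Then
\[\Vol(\hat g)=\frac{(2\pi)^N}{N!}\,|c_1^N[M]|=|k_1\cdots k_N|\,\Vol(g).\]
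This is impossible, because the ratio of the volumes is close to $1$ and different from $1$.
\end{proof}

\end{document}
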